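\documentclass[a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{times}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\dd}{\mathinner{\ldotp\ldotp}}
\newcommand{\Sy}{\mathsf{S}}
\newcommand{\flag}{\mathrm{flag}}
\newcommand{\code}{\mathrm{code}}
\newcommand{\FF}{\mathbb{F}}
\setenumerate{itemsep=0ex, parsep=1pt, topsep=2pt}

\title{Synchronizing Hierarchies: Optimal-Space Streaming Pattern Matching\\
and High-Probability Matching in $o(\log m)$ Words}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In streaming pattern matching, a pattern of length $m$ is preprocessed and discarded, a text of length $n$ arrives one symbol at a time, and each occurrence of the pattern must be announced as soon as it ends. Porat and Porat (FOCS 2009) solved this problem with high probability in $\Oh(\log m\log n)$ bits. For constant error probability, Clifford et al.\ (CPM 2011) placed its space complexity between $\Omega(\log m)$ and $\Oh(\log^2 m)$ bits. To our knowledge, neither upper bound has been improved since.

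We close the gap for constant error by showing that the space complexity is $\Theta(\log m)$ bits. Our algorithm, which is non-uniform, uses $\Oh(\log m\log\frac1\delta)$ bits on a text of any length, and any $m$ consecutive answers are simultaneously correct with probability at least $1-\delta$. We also show that the Porat--Porat bound is not optimal in its original setting: a uniform algorithm gives all $n$ answers correctly, with probability $1-n^{-c}$, in $\Oh(\log n\log m/\log\log m)$ bits. Both results build on the idea behind string synchronizing sets of Kempa and Kociumaka (STOC 2019). Instead of remembering where a candidate occurrence began, we let the text mark the positions at which it is to be checked.
\end{abstract}

\section{Introduction}\label{sec:intro}

Pattern matching asks for the occurrences of a pattern $P$ of length $m$ in a text $T$ of length $n$. The Knuth--Morris--Pratt algorithm~\cite{KMP} reads the text once, but it keeps $\Theta(m)$ words describing the pattern. Other classical algorithms~\cite{GS,CP,KR} have only $\Oh(1)$ words of their own, but they return to earlier symbols of the pattern or the text, which therefore have to be stored somewhere. The \emph{streaming model} charges for all storage. The text is seen once, the pattern is unavailable after preprocessing, and after each symbol the algorithm says whether an occurrence has just ended.

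Porat and Porat~\cite{PP} discovered that, with randomization, $\Oh(\log m)$ words of $\Oh(\log n)$ bits suffice in this model. Their algorithm has one level for each prefix of $P$ of length $1,2,4,\ldots$ A level holds a fingerprint of its prefix, and the position and a fingerprint of the text at which its oldest candidate begins. Later work simplified the scheme~\cite{EJS}, achieved constant time per symbol~\cite{BG}, and extended it to dictionaries~\cite{Dict}, mismatches~\cite{CKP}, and edits~\cite{BK}. We are not aware of any improvement to the space bound for the basic problem.

\paragraph{Constant Error Probability}
Tolerating more errors does not make this scheme smaller than $\Theta(\log^2m)$ bits. A position takes $\log m$ bits, and so does a polynomial fingerprint of a string of length $m$, whatever the error probability. Clifford, Jalsenius, Porat, and Sach~\cite{CJPS} studied algorithms that give each answer correctly with constant probability. They showed that many variants of pattern matching need $\Omega(m)$ bits, whereas exact matching was left between $\Omega(\log m)$ and $\Oh(\log^2m)$ bits.

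We prove that the lower bound is the truth. Our algorithm uses $\Oh(\log m\log\frac1\delta)$ bits, independently of the length of the text, and any $m$ consecutive answers are all correct with probability at least $1-\delta$ (Theorem~\ref{thm:main}). For constant $\delta$, its whole memory is the size of a constant number of pointers into the pattern. By a union bound, all $n$ answers are correct with probability $2/3$ in $\Oh(\log m\log\frac{2n}{m})$ bits. The algorithm is non-uniform: its transition function refers to a fixed table that depends only on $m$ and the alphabet. The lower bound covers such algorithms, so the space complexity is $\Theta(\log m)$ bits (Theorem~\ref{thm:opt}).

\paragraph{High Probability}
For error probability $n^{-c}$, the bound above is no better than that of Porat and Porat. Here one might expect $\log m$ words to be necessary, since each of the $\log m$ levels performs an equality test that must almost never fail.

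Our second result shows that they are not. We give a uniform polynomial-time algorithm that answers correctly at all positions, with probability $1-n^{-c}$, using $\Oh(\log m/\log\log m)$ words (Theorem~\ref{thm:whp}). We do not prove a matching lower bound in this regime. Both of our results concern space only. Unlike~\cite{BG}, they preprocess the pattern offline and do not achieve constant time per symbol.

\paragraph{Our Techniques}
The starting point is the notion of a \emph{string synchronizing set}, introduced by Kempa and Kociumaka~\cite{KK} for BWT construction and LCE queries (see~\cite{EK} for a recent construction). Positions are sampled by a rule that looks only at the nearby text, so equal fragments are cut in the same way. One then works with the string of phrases between the samples, and describes periodic stretches by their lengths. We use this idea to eliminate stored positions. If every occurrence of $P$ is cut at the same offsets, then a candidate need not know how old it is. It simply waits for the next cut.

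The known constructions need far more memory than we have, so we build a \emph{synchronizing hierarchy} tailored to $P$, which can be followed online with $\Oh(1)$ bits per level on average. It relies on the observation that the cuts have to be consistent but need not be meaningful: a cut made because of a hash collision does no harm if it is made in every occurrence. The hierarchy also gives every symbol a consistent address within its phrase, which lets us hash phrases into $\Oh(1)$ bits. For high probability, we again test phrases with short hashes. The few collisions are recorded in a sketch shared by many levels, and they are exposed later, when the text itself repeats the phrases that we could not afford to store.

Several ingredients have earlier sources. The cascade of prefixes is from~\cite{PP}. Locally consistent parsing goes back to~\cite{SV,MSU}, and it was used in streaming $k$-edit matching in~\cite{BK}. Peeling a leading run off the pattern at each level resembles Je\.z's recompression~\cite{Jez}, and the phrases of Section~\ref{sec:whp} are return words~\cite{Durand}. Haeupler~\cite{Haeupler} combined short hashes with error correction for document exchange, power-sum sketches appear in~\cite{CKP}, and our table is obtained by a Newman-style argument~\cite{Newman}.

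\paragraph{Organization of the Paper}
Section~\ref{sec:prelim} fixes the model and the tools. Section~\ref{sec:hier} defines synchronizing hierarchies, and Section~\ref{sec:const} derives the constant-error algorithm from them. The high-probability algorithm (Section~\ref{sec:whp}) can be read independently. We discuss optimality in Section~\ref{sec:opt} and construct the hierarchies in Section~\ref{sec:build}.

\section{Preliminaries}\label{sec:prelim}

Strings are over $\Sigma=[0\dd\sigma)$, and $T(i\dd j]$ denotes $T[i+1]\cdots T[j]$. A string $Y$ \emph{occurs at shift} $s$, and \emph{ends at} $s+|Y|$, if $T(s\dd s+|Y|]=Y$. Logarithms are binary. We assume $m\ge 2^{16}$, since otherwise we can store $P$ and the last $m$ symbols.

\begin{lemma}[Fine and Wilf~\cite{FW}]\label{lem:fw}
If $p$ and $q$ are periods of a string of length at least $p+q$, then so is $\gcd(p,q)$.
\end{lemma}

\subsection{The Streaming Model}
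A randomized preprocessing phase reads $P$ and produces an initial memory state. The algorithm then receives $T[1],T[2],\ldots$, and after $T[t]$ it answers whether $P$ ends at $t$. Its \emph{space} is the largest number of bits held while the text is read. This includes everything retained about $P$ and all stored random bits. The text is fixed before the random bits are drawn. We assume $\sigma=m^{\Oh(1)}$, except in Section~\ref{sec:whp}, where $\sigma=n^{\Oh(1)}$ suffices.

\subsection{Hashing}
Identify $\Sigma$ with a set of nonzero elements of the field $\FF$ of size $2^W$. For a random $x\in\FF$, the \emph{fingerprint} of $Y$ is $\varphi(Y)=\sum_i Y[i]x^i$~\cite{KR}. Two distinct strings of length at most $N$ collide with probability at most $N/2^W$, and the fingerprint of a growing string can be maintained in $\Oh(W)$ bits. A random polynomial of degree less than $d$ over a binary field, with its values truncated, gives a $d$-wise independent function described by $d$ field elements.

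\begin{lemma}[\cite{AGHP}]\label{lem:bias}
There is a random function $g:[0\dd U)\to\{0,1\}$, described and evaluated in $\Oh(\log U)$ bits, such that $\Pr[\bigoplus_{i\in I}g(i)=0]\le\frac23$ for every nonempty $I\subseteq[0\dd U)$.
\end{lemma}

\begin{lemma}[\cite{Massey}]\label{lem:sparse}
Let $E$ be a vector over $\FF$ whose coordinates are named by distinct nonzero elements $\xi\in\FF$. If $E$ has at most $d$ nonzero entries, then from the power sums $\sum_\xi E[\xi]\xi^i$ for $i\in[0\dd 2d)$ one can compute, in polynomial time and $\Oh(dW)$ bits, a polynomial whose roots are exactly the coordinates of these entries.
\end{lemma}

\section{Synchronizing Hierarchies}\label{sec:hier}

A \emph{hierarchy} of height $r$ consists of integers $e_0,\ldots,e_{r-1}\ge1$ and, for each $j<r$, a function that assigns to every string a \emph{label} $\alpha$, $\beta$, or $\bot$. It defines sets of \emph{marks} $\Sy_0\supseteq\cdots\supseteq\Sy_r$ in any text $T$. We put $\Sy_0=[0\dd|T|]$. The \emph{$j$-phrases} are the fragments between consecutive $j$-marks, and the \emph{$j$-tail} at $t$ is $T(t'\dd t]$, where $t'$ is the last $j$-mark not exceeding $t$. The set $\Sy_{j+1}$ consists of $0$ and of those $j$-marks at which the last $e_j+1$ $j$-phrases have labels $\alpha^{e_j}\beta$ under the $j$th function. Whether $t$ is a mark depends only on $T[1\dd t]$.

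\begin{definition}\label{def:hier}
A hierarchy is \emph{synchronizing for $P$} if there are $0=\ell_0<\cdots<\ell_r\le m$ such that:
\begin{enumerate}
\item for $j<r$, the $j$-phrases of the text $P(\ell_j\dd m]$ begin with $e_j$ copies of a string $u_j$ labeled $\alpha$ followed by a string $v_j$ labeled $\beta$, and $\ell_{j+1}=\ell_j+e_j|u_j|+|v_j|$;
\item the text $P(\ell_r\dd m]$ consists of $k\ge0$ copies of one $r$-phrase $u$, followed by its $r$-tail $z$.
\end{enumerate}
\end{definition}

The next two facts play the roles of the consistency and density conditions of~\cite{KK}. Marks are guaranteed only inside occurrences of prefixes of $P$, and they may also appear at many unrelated places.

\begin{fact}\label{fct:cons}
If $t$ is a $j$-mark of $T$ and $i\le j$, then the $i$-marks of $T$ from $t$ on are the $i$-marks of the text $T(t\dd|T|]$, shifted by $t$. Every $(j+1)$-phrase is a concatenation of $j$-phrases whose labels end with $\alpha^{e_j}\beta$.
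\end{fact}
\begin{proof}
We use induction on $j$. A positive $(j+1)$-mark $t$ ends a $j$-phrase labeled $\beta$. This phrase cannot take part in an occurrence of $\alpha^{e_j}\beta$ that ends later, so every such occurrence lies entirely after $t$.
\end{proof}

\begin{fact}\label{fct:anchor}
If $P[1\dd\ell_j]$ occurs at shift $s$, then $s+\ell_j$ is a $j$-mark, and $[s\dd s+\ell_j)$ contains at most one $j$-mark.
\end{fact}
\begin{proof}
The case $j=0$ is trivial. Let $P[1\dd\ell_{j+1}]$ occur at shift $s$. By induction and Fact~\ref{fct:cons}, the $j$-mark $s+\ell_j$ is followed by the phrases $u_j,\ldots,u_j,v_j$. Hence $s+\ell_{j+1}$ is a $(j+1)$-mark, and there is none strictly between $s+\ell_j$ and $s+\ell_{j+1}$. The interval $[s\dd s+\ell_j]$ has at most two $j$-marks. It cannot contain two $(j+1)$-marks, because these would enclose at least two $j$-phrases.
\end{proof}

The following proposition, proved in Section~\ref{sec:build}, is all that we need to know about the construction.

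\begin{proposition}\label{prop:hier}
Every pattern $P$ has a synchronizing hierarchy with the following properties.
\begin{enumerate}[label=\rm(\alph*)]
\item\label{h:size} $r\le\sum_{j<r}\log(e_j+1)\le2\log m$.
\item\label{h:long} Either $|z|\ge m/5$, or $k|u|\ge m/5$, or every $r$-phrase of every text has length at least $m/5$.
\item\label{h:addr} For $j<r$, each $j$-tail $Y$ has an \emph{address} $a_j(Y)\in[0\dd m^2)\cup\{\infty\}$. Along the proper prefixes of a $j$-phrase labeled $\alpha$ or $\beta$, the addresses are finite and strictly increasing.
\item\label{h:track} A deterministic streaming algorithm with $\Oh(\log m)$ bits can tell, after each symbol and for each $j$, whether the current position is a $j$-mark and (for $j<r$) what the address of the current $j$-tail is. Its transition function depends only on $m$ and $\sigma$.
\end{enumerate}
\end{proposition}

For a $j$-phrase $Y$ with finite, increasing addresses, we define
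\[\code_j(Y)=\{\sigma\cdot a_j(Y[1\dd i-1])+Y[i] : i\in[1\dd|Y|]\}\subseteq[0\dd\sigma m^2).\]
Sorting this set and reducing its elements modulo $\sigma$ recovers $Y$. Thus distinct phrases have distinct codes.

\section{Pattern Matching with Constant Error}\label{sec:const}

Fix the hierarchy of Proposition~\ref{prop:hier}. It does not depend on any random choice made in this section. Let $b=\lceil\log_{3/2}(20/\delta)\rceil$, and let $g:[0\dd\sigma m^2)\to\{0,1\}^b$ consist of $b$ independent copies of the function of Lemma~\ref{lem:bias}. For a $j$-phrase $Y$, we put
\[h_j(Y)=\bigoplus_{i}g\big(\sigma\cdot a_j(Y[1\dd i-1])+Y[i]\big),\]
omitting terms with an infinite address. Each level accumulates this value in $b$ bits as the symbols arrive, and all levels share $g$. If $Y\ne Y'$ are $j$-phrases with labels in $\{\alpha,\beta\}$, then their codes differ, so
\begin{equation}\label{eq:coll}
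\Pr[h_j(Y)=h_j(Y')]\le(2/3)^b.
\end{equation}

\subsection{The Nonperiodic Case}

We attach to each $j$-mark $t$ a bit $\flag_j(t)$, meant to say that $P[1\dd\ell_j]$ ends at $t$. All flags at level $0$ are $1$, and $\flag_j(0)=0$ for $j>0$. Consider a positive $(j+1)$-mark $t$, let $e=e_j$, and let $q_0<\cdots<q_{e+1}=t$ be the last $j$-marks. We set $\flag_{j+1}(t)=1$ if
\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} the phrases $T(q_{i-1}\dd q_i]$ have hash $h_j(u_j)$ for $i\in[1\dd e]$ and hash $h_j(v_j)$ for $i=e+1$, and
\item\label{F2} $\flag_j(q_0)=1$.
\end{enumerate}

\begin{lemma}\label{lem:flag}
Let $t$ be a $j$-mark. If $P[1\dd\ell_j]$ ends at $t$, then $\flag_j(t)=1$. Otherwise, $\Pr[\flag_j(t)=1]\le(2/3)^b$.
\end{lemma}
\begin{proof}
We use induction on $j$. The cases $j=0$ and $t=0$ are trivial, so consider a positive $(j+1)$-mark $t$. If $P[1\dd\ell_{j+1}]$ ends at $t$, then by Facts~\ref{fct:cons} and~\ref{fct:anchor} the last phrases are $u_j,\ldots,u_j,v_j$, and $P[1\dd\ell_j]$ ends at $q_0$. So both conditions hold.

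Otherwise, note that the marks $q_i$ do not depend on $g$, and that the phrases between them have labels $\alpha$ and $\beta$. If one of these phrases differs from its counterpart in $u_j,\ldots,u_j,v_j$, then \eqref{eq:coll} bounds the probability of \ref{F1}. If none does, then $P[1\dd\ell_j]$ does not end at $q_0$, and the inductive hypothesis bounds the probability of \ref{F2}.
\end{proof}

Observe that the bound does not grow with the number of levels, because one wrong phrase is enough to reject. This is why the marks must not depend on $g$.

If every $e_j$ equals $1$, then each level needs only its last two hashes and its last three flags. If also $k=0$, we can answer at $t$ by comparing the $r$-tail with $z$ and, if they are equal, returning the flag of the last $r$-mark.

\subsection{The General Case}

When $e_j$ is large, condition \ref{F1} can be tested with a counter, but we cannot store the last $e_j+2$ flags in order to test \ref{F2}. We use the fact that flags are constant inside a run. For a bit $f_j$ chosen below, we add a third condition to the definition of $\flag_{j+1}(t)$:
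\begin{enumerate}[label=(F\arabic*),start=3]
\item\label{F3} $\flag_j(q_i)=f_j$ for all $i\in[2\dd e]$.
\end{enumerate}

\begin{fact}\label{fct:two}
For any fixed $g$ and $f_0,\ldots,f_{j-1}$, the flag of a $j$-mark preceded by two $j$-phrases is a function of these two strings.
\end{fact}
\begin{proof}
This is trivial for $j=0$. For a $(j+1)$-mark $t$, Fact~\ref{fct:cons} shows that $q_0$ does not precede the previous $(j+1)$-mark. The $(j+1)$-phrase ending at that mark contains at least two $j$-phrases. Hence each $q_i$ is preceded by two $j$-phrases lying inside the last two $(j+1)$-phrases. By Fact~\ref{fct:cons} and induction, these two $(j+1)$-phrases determine \ref{F1}--\ref{F3}.
\end{proof}

After drawing $g$, the preprocessing lets $f_j$, for $j=0,1,\ldots$, be the flag of a $j$-mark preceded by the phrases $u_j,u_j$. Then \ref{F3} holds in every occurrence of $P[1\dd\ell_{j+1}]$, so the first part of Lemma~\ref{lem:flag} remains true. The proof of the second part used only that a flag equal to $1$ implies \ref{F1} and \ref{F2}, so it is unchanged.

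To evaluate the conditions, level $j$ counts the consecutive phrases with hash $h_j(u_j)$, up to $e_j$. It also remembers how many marks ago it saw each of the three latest flags different from $f_j$, with these distances capped at $e_j+2$. This decides \ref{F3}. If \ref{F3} holds, then among $q_0,\ldots,q_{e+1}$ only $q_0$, $q_1$, and $q_{e+1}$ can have a flag different from $f_j$. All such marks are remembered, so \ref{F2} is decided as well. Level $j$ thus takes $\Oh(b+\log(e_j+1))$ bits.

\paragraph{The End of the Pattern}
We maintain the length (capped at $m+1$) and the fingerprint of the $r$-tail, with $W=\lceil\log(10\sigma m^2/\delta)\rceil$. Using both, we compare the tail with $z$ and every completed $r$-phrase with $u$. For $k=0$, we answer as in the nonperiodic case.

For $k\ge1$, let the \emph{run} be the number of consecutive $r$-phrases equal to $u$ that end at the last $r$-mark. We store the run, capped at $k+2$, and the flags of the first two marks of the run, counting the mark at which it starts. The answer is \emph{no} unless the tail equals $z$ and the run is at least $k$. In that case:
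\begin{enumerate}
\item if the run is $k$ or $k+1$, we return the flag of the $r$-mark $q=t-|z|-k|u|$, which is one of the two stored;
\item if the run is at least $k+2$, we return a precomputed bit, telling whether $P[1\dd m-|z|]$ is a suffix of $u^{k+2}$.
\end{enumerate}
Call a position \emph{doubtful} if, when all comparisons are correct, its answer is read from a flag. The set of doubtful positions depends only on $P$ and $T$.

\begin{lemma}\label{lem:end}
Suppose that the comparisons are correct. Then an answer can be wrong only at a doubtful position, and only if the flag read there is wrong. Any $m$ consecutive positions include at most $10$ doubtful ones.
\end{lemma}
\begin{proof}
If $P$ ends at $t$, then Facts~\ref{fct:cons} and~\ref{fct:anchor} show that the tail is $z$ and the run is at least $k$. Conversely, under these two conditions, $P$ ends at $t$ if and only if $P[1\dd\ell_r]$ ends at $q=t-|z|-k|u|$. If $k\ge1$ and the run is at least $k+2$, then $q-|u|$ and $q-2|u|$ are $r$-marks. By Fact~\ref{fct:anchor}, $P[1\dd\ell_r]$ can then end at $q$ only if $\ell_r<2|u|$, so the precomputed bit is the right answer.

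For the count, we use Proposition~\ref{prop:hier}\ref{h:long}. A doubtful position $t$ has the mark $t-|z|$ and no mark in $(t-|z|\dd t]$. Hence doubtful positions are more than $|z|$ apart, and they are at least as far apart as the $r$-marks. In the first and third alternatives, this leaves at most $5$ of them. In the second, the mark $t-|z|$ completes the $k$th or the $(k+1)$st phrase of a maximal run. Marks of either kind are at least $k|u|\ge m/5$ apart, which leaves at most $10$.
\end{proof}

The answers at $m$ consecutive positions depend on $m$ comparisons of tails and on at most $4m$ comparisons of phrases, since the phrases relevant to position $t$ end after $t-|z|-(k+2)|u|\ge t-3m$. Fingerprints matter only when the lengths agree, so some comparison fails with probability at most $5m^2/2^W\le\delta/2$. By Lemmas~\ref{lem:flag} and~\ref{lem:end}, some relevant flag is wrong with probability at most $10(2/3)^b\le\delta/2$. The function $g$ takes $\Oh(b\log m)$ bits, and so do the levels, by Proposition~\ref{prop:hier}\ref{h:size}.

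\begin{theorem}\label{thm:main}
For every $\delta\in(0,\frac13]$ and $\sigma=m^{\Oh(1)}$, there is a (non-uniform) streaming pattern matching algorithm that uses $\Oh(\log m\log\frac1\delta)$ bits and has the following guarantee. For every pattern of length $m$, every text, and every $m$ consecutive positions, all answers at these positions are correct with probability at least $1-\delta$.
\end{theorem}

\section{Pattern Matching with High Probability}\label{sec:whp}

In this section, $m\le n$ and a \emph{word} has $W=C\lceil\log n\rceil$ bits, for a sufficiently large constant $C$. We assume that $\varphi$ is injective on the substrings of $P$ and $T$, which fails with probability $\Oh(n^5/2^W)$. Our parameters are
\[K=\lfloor(\log m)^{1/4}\rfloor\ge2,\qquad X=2^{K^2},\qquad R=2K,\qquad b=\lceil W/K\rceil\ge CK^3.\]

\subsection{Prefixes as Synchronizing Sets}

We now redefine marks and phrases. For a sequence of prefixes $Q_g=P[1\dd p_g]$, a \emph{$g$-mark} is a position at which $Q_g$ ends, and a \emph{$g$-phrase} is a fragment between consecutive $g$-marks. We start with $p_0=1$. If $Q_g$ occurs in $P$ only once, we stop and put $r=g$. Otherwise, the \emph{template} of level $g$ is the maximal initial run of equal $g$-phrases of $P$, followed by the next $K$ phrases, or by all remaining ones if there are fewer. We let $p_{g+1}$ be the end of the template.

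Note that $Q_g$ is a suffix of $Q_{g+1}$. Hence $g+1=r$ whenever the template reaches the last $g$-mark of $P$.

\begin{lemma}\label{lem:grow}
\begin{enumerate}[label=\rm(\arabic*)]
\item A position is a $(g+1)$-mark if and only if it is a $g$-mark and the last $g$-phrases spell the template of level $g$.
\item\label{g:sep} For $1\le g<r$, any two $g$-marks of any text are more than $p_{g-1}$ apart.
\item $r=\Oh(\log m/\log K)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The string $Q_{g+1}$ is $Q_g$ followed by the template, and it determines the occurrences of $Q_g$ inside it.

(2) Since $g<r$, the template of level $g-1$ contains a phrase different from its first phrase $u$. The string $Q_{g-1}u$ has period $|u|$. It has no shorter period, since that would give an occurrence of $Q_{g-1}$ between two consecutive ones. Suppose that $Q_g$ has a period $\pi\le p_{g-1}$. Lemma~\ref{lem:fw}, applied to $Q_{g-1}u$, shows that $|u|$ divides $\pi$. So $Q_g$ has period $|u|$. Its $(g-1)$-marks are then invariant under shifts by $|u|$, and all its $(g-1)$-phrases equal $u$, a contradiction.

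(3) For $1\le g\le r-2$, the template of level $g$ has more than $K$ phrases, so (2) gives $p_{g+1}>Kp_{g-1}$.
\end{proof}

\emph{Step} $g$ of the algorithm turns $g$-marks into $(g+1)$-marks. It maintains the fingerprint of the text since the last $g$-mark, and it labels each completed phrase with one of the at most $K+1$ distinct strings of the template, or with none. To recognize the template, it keeps the labels of the last phrases, as many as follow the initial run of the template, and the capped length of the run preceding them. Apart from the data used for labeling, this takes $\Oh(1)$ words.

The $r$-marks solve the problem. As $Q_r$ occurs in $P$ only once, $P$ ends at $t$ if and only if the text since the last $r$-mark equals $P(p_r\dd m]$, which we test by fingerprints.

A \emph{full} step labels phrases by comparing their fingerprints with stored ones, which takes $\Oh(K)$ words. We can afford only a few such steps. Call step $g$ \emph{cheap} if $1\le g\le r-2$ and $\lfloor\log_Xp_{g-1}\rfloor=\lfloor\log_Xp_{g+2}\rfloor$, and make the other steps full. There are at most $2+3\log_Xm=\Oh(1+\log m/K^2)$ full steps.

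\subsection{Tentative Marks}

A \emph{stage} is a maximal sequence of cheap steps $a,\ldots,a'-1$ together with the full step $a'$. Fix a stage, and assume that it receives the true $a$-marks of $T$. We number them $1,2,\ldots$ and call these numbers \emph{indices}. The index of a fragment ending at an $a$-mark is the index of that mark. As $p_{a'+1}<Xp_{a-1}$, Lemma~\ref{lem:grow}\ref{g:sep} shows that $Q_{a'+1}$ has fewer than $X$ $a$-marks. In particular, $a'-a<X$.

A \emph{key} is a pair $\kappa=(g,v)$, where $g\in[a\dd a')$ and $v$ is a string in the template of level $g$. There are at most $(K+1)X\le X^2$ keys, and we refer to them by number. Let $f$ be a $(2R+2)$-wise independent function with $b$-bit values. For each key we store only $f(\kappa,\varphi(v))$. A fragment $Y$ between two $a$-marks \emph{passes for} $\kappa$ if the indices of these marks differ by at most $X$ and $f(\kappa,\varphi(Y))=f(\kappa,\varphi(v))$.

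Cheap steps work with \emph{tentative} marks and phrases. The tentative $a$-marks are the true ones. Step $g$ labels a tentative $g$-phrase with the first key of level $g$ for which it passes, if there is one. It emits a tentative $(g+1)$-mark when the labels spell the template. A phrase $Y$ labeled $(g,v)$ is \emph{genuine} if $Y=v$, and an \emph{impostor} otherwise.

The preprocessing redraws $f$ until no fragment between $a$-marks of $Q_{a'+1}$ passes for a key whose string has a different fingerprint. One attempt fails with probability at most $X^42^{-b}\le\frac12$, so this at most doubles the probability of any event.

\begin{fact}\label{fct:inside}
Let $P[1\dd x]$ occur at shift $s$, where $x\le p_{a'+1}$. For $g\in[a\dd a']$, the tentative $g$-marks in $[s+p_g\dd s+x]$ are the true ones. For $g<a'$, a phrase between them is labeled $(g,v)$ if and only if it equals $v$.
\end{fact}
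\begin{proof}
We use induction on $g$. The claim about labels follows from the claim about marks and the choice of $f$. At a position $t\ge s+p_{g+1}$, step $g$ inspects only as many phrases as the template has, and at least that many lie in $[s+p_g\dd t]$. Its decision is therefore correct by Lemma~\ref{lem:grow}(1).
\end{proof}

\subsection{The Ledger}

Impostors are too likely to be ignored, and one impostor may be repeated many times. We record the labeled phrases in a way that lets us detect impostors afterwards.

An \emph{epoch} is a range of indices $[iX\dd(i+2)X)$ for an integer $i\ge0$. At most two epochs are live at any time. Each has a \emph{ledger}, which records the labeled phrases of all cheap steps of the stage whose indices lie in the epoch. Indices are stored relative to the start of the epoch. Let $d$ be another $(2R+2)$-wise independent function with $b$-bit values. A ledger consists of:
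\begin{enumerate}
\item for each key $\kappa$, a \emph{dirty} bit, the index $i_\kappa$ of the last phrase in the \emph{chain} of $\kappa$, and a $b$-bit \emph{digest};
\item $4R$ power sums (Lemma~\ref{lem:sparse}) of a vector $E$ with one coordinate for each pair of a key and an index;
\item a \emph{list} of at most $2R$ entries, each holding a key, a fingerprint, and an index.
\end{enumerate}
Initially, the chains and the list are empty, no key is dirty, and $E=0$. A phrase $Y$ with label $\kappa$ and index $i$ is recorded as follows. If the chain of $\kappa$ is nonempty and $d(\kappa,i_\kappa,\varphi(Y))$ differs from the digest, then $\kappa$ becomes dirty, and it stays dirty. Then:
\begin{itemize}
\item If $\kappa$ is dirty, we create a list entry for $(\kappa,\varphi(Y))$ unless it exists, and we set its index to $i$. If the list overflows, the algorithm gives up.
\item Otherwise, $Y$ joins the chain. We add $\varphi(Y)$ to $E[\kappa,i]$ and, if the chain was nonempty, subtract $\varphi(Y)$ from $E[\kappa,i_\kappa]$. We then set $i_\kappa=i$ and replace the digest with $d(\kappa,i,\varphi(Y))$.
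\end{itemize}
Thus the entry of $E$ for a chain member is its fingerprint minus that of the next member. For the last member, it is just the fingerprint. A \emph{slip} occurs when a phrase joins a chain although it differs from the previous member.

\begin{lemma}\label{lem:few}
With probability $1-\Oh(2^{-W})$, a given epoch has at most $R$ distinct pairs of a key and an impostor string labeled with it, and at most $R$ slips. In that case, its list does not overflow.
\end{lemma}
\begin{proof}
Every recorded phrase belongs to a family of at most $2X^2$ fragments that depends only on the true $a$-marks. So there are at most $2X^4$ possible pairs $(\kappa,Y)$, where $\kappa=(g,v)$ and $Y\ne v$. Each requires $f(\kappa,\varphi(Y))=f(\kappa,\varphi(v))$. For $R+1$ distinct pairs, these equations involve at most $2R+2$ arguments, and each has an argument of its own. They hold together with probability $2^{-b(R+1)}$, or at most twice that after redrawing.

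A slip requires $d(\kappa,i,\varphi(Y))=d(\kappa,i,\varphi(Y'))$, where $Y$ is the previous member, $i$ is its index, and $Y'\ne Y$. There are at most $4X^6$ such triples $(\kappa,Y,Y')$. Different slips have different pairs $(\kappa,i)$, so any $R+1$ of these equations that could occur together are independent.

Since $4X^6\le2^{b/2}$, each of the two bounds fails with probability at most $2(4X^62^{-b})^{R+1}\le2\cdot2^{-bR/2}\le2^{1-W}$. Finally, a key becomes dirty only after two different strings were labeled with it, one of which is an impostor. So the list has at most $R$ entries for impostors and at most $R$ for genuine strings.
\end{proof}

\subsection{Audits}

To find the impostors, we need the true fingerprints of the keys. We take them from the text that follows. For $g\in[a\dd a']$, let $D_g<X$ be the number of $a$-marks of $P$ in $(p_g\dd p_{a'}]$. We precompute these numbers and a checksum $\sum_{\kappa=(g,v)}\varphi(v)y^{\kappa}$, where $y\in\FF$ is random and keys are identified with their numbers.

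An \emph{audit} runs from a tentative $a'$-mark $t_1$ to the next one, $t_2$. Let $I$ be the index of $t_1$. After recording the phrases that end at $t_1$, we copy the ledger of a live epoch containing all positive indices in $(I-X\dd I]$. For each key $\kappa$, the \emph{reference} $\rho_\kappa$ is the fingerprint of the first phrase labeled $\kappa$ that ends in $(t_1\dd t_2]$. When it appears, we update the copy and then forget it:
\begin{enumerate}
\item we subtract $\rho_\kappa$ from $E[\kappa,i_\kappa]$ if the chain of $\kappa$ is nonempty;
\item we tag the list entries of $\kappa$ whose fingerprint is not $\rho_\kappa$;
\item we add $\rho_\kappa y^\kappa$ to a running sum.
\end{enumerate}
At $t_2$, a \emph{suspect} is a pair $(\kappa,i)$ that has $E[\kappa,i]\ne0$ or belongs to a tagged entry. The audit \emph{succeeds} if every key has received a reference, the running sum equals the checksum, and no suspect $((g,v),i)$ has $i>I-D_g$.

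The references do not depend on $y$. So, except with probability $X^2/2^W$ per audit, the checksum matches only if $\rho_{(g,v)}=\varphi(v)$ for all keys. We assume this, together with the event of Lemma~\ref{lem:few} for all epochs. With correct references, every nonzero entry of $E$ comes from a slip or from a chain ending in an impostor. There are at most $2R$ of them, so Lemma~\ref{lem:sparse} lets us list the suspects. Moreover, for any $\theta$,
\begin{equation}\label{eq:suspect}
\text{$\kappa$ has a suspect with index $>\theta$}\iff\text{$\kappa$ has a recorded impostor with index $>\theta$.}
\end{equation}
For the list, this is clear. In a chain, the last impostor has a nonzero entry, and all later members have zero entries.

\begin{lemma}\label{lem:audit}
Let $u$ be the first phrase in the template of level $a'$.
\begin{enumerate}[label=\rm(\arabic*)]
\item If the audit starting at $t_1$ succeeds, then $Q_{a'}$ ends at $t_1$.
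\item If $Q_{a'}u$ ends at $t_2$, then an audit runs from $t_1=t_2-|u|$ to $t_2$ and succeeds.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $s=t_1-p_{a'}$.

(1) We go from right to left through the templates of levels $a'-1,\ldots,a$, which together partition $P(p_a\dd p_{a'}]$. We maintain the following invariant at a boundary $x$ of this partition: $T(s+x\dd t_1]=P(x\dd p_{a'}]$, and $s+x$ is a tentative mark whose index is $I$ minus the number of $a$-marks of $P$ in $(x\dd p_{a'}]$. When $x=p_{g+1}$, this mark is a tentative $(g+1)$-mark, so the labels of the preceding tentative $g$-phrases spell the template of level $g$. The invariant holds at $x=p_{a'}$.

Let $v=P(x'\dd x]$ be the next phrase, in the template of level $g$. The tentative $g$-phrase ending at $s+x$ is labeled $(g,v)$, and its index exceeds $I-D_g$. It is recorded in the copied ledger, so by \eqref{eq:suspect} it equals $v$. It therefore starts at $s+x'$, which is a tentative $g$-mark and hence a true $a$-mark. Now $Q_av$ ends both at $s+x$ in $T$ and at $x$ in $P$, so the intervals $(s+x'\dd s+x]$ and $(x'\dd x]$ contain equally many $a$-marks. This gives the invariant at $x'$. At the end, $Q_a$ ends at $s+p_a$ and is followed by $P(p_a\dd p_{a'}]$.

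(2) By Fact~\ref{fct:inside}, $t_1$ and $t_2$ are consecutive tentative $a'$-marks, and all labeled $g$-phrases ending in $(s+p_g\dd t_2]$ are genuine. These include the references and, since $s+p_g$ has index $I-D_g$, all recorded $g$-phrases with a larger index.

By \eqref{eq:suspect}, it remains to show that every key $(g,v)$ receives a reference. Let $v$ end at $x\le p_{a'}$ in its template. Choose $i\ge1$ with $p_{a'}<x+i|u|\le p_{a'}+|u|$. As $Q_{a'}u$ has period $|u|$, the prefix $P[1\dd x]$ occurs in $T$ at shift $s+i|u|$. By Fact~\ref{fct:inside}, a phrase labeled $(g,v)$ ends at $s+x+i|u|\in(t_1\dd t_2]$.
\end{proof}

The full step $a'$ labels tentative $a'$-phrases by their fingerprints, except that it assigns the label $u$ only if the audit spanning the phrase succeeds. Suppose that it emits a mark. The template starts with $u$, so Lemma~\ref{lem:audit}(1) shows that $Q_{a'}$ precedes the matched phrases, and the mark is true. Conversely, inside an occurrence of $Q_{a'+1}$, the tentative $a'$-marks from offset $p_{a'}$ on are the true ones by Fact~\ref{fct:inside}, and every phrase equal to $u$ passes its audit by Lemma~\ref{lem:audit}(2). So the stage outputs exactly the true $(a'+1)$-marks.

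Each stage was analyzed on the true input marks. By induction over the steps and a union bound over all stages, epochs, and audits, the algorithm errs with probability at most $n^{\Oh(1)}2^{-W}$, where the exponent does not depend on $C$.

It remains to count the space. A cheap step has at most $K+1$ keys. Each takes $\Oh(b+\log X)$ bits in total, over the stored values of $f$, the two ledgers, and the copy. This is $\Oh(W+K^3)=\Oh(W)$ bits per step. Every full step, and every stage with its seeds, power sums, and lists, takes $\Oh(K)$ further words. The total number of words is
\[\Oh\Big(\frac{\log m}{\log K}+K\Big(1+\frac{\log m}{K^2}\Big)\Big)=\Oh\Big(\frac{\log m}{\log\log m}\Big).\]

\begin{theorem}\label{thm:whp}
For every constant $c>0$, $m\le n$, and $\sigma=n^{\Oh(1)}$, there is a uniform streaming pattern matching algorithm that uses $\Oh(\log n\log m/\log\log m)$ bits and gives all $n$ answers correctly with probability at least $1-n^{-c}$. It spends $(m\log n)^{\Oh(1)}$ time per symbol, and the same expected time on preprocessing.
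\end{theorem}

\section{Optimality}\label{sec:opt}

The lower bound is known~\cite{CJPS}. We repeat the short argument to show that it applies to our model.

\begin{theorem}\label{thm:opt}
For $2\le\sigma\le m^{\Oh(1)}$, the space complexity of streaming pattern matching is $\Theta(\log m)$ bits, both when each answer must be correct with probability $\frac23$ and when every $m$ consecutive answers must be simultaneously correct with probability $\frac23$.
\end{theorem}
\begin{proof}
Theorem~\ref{thm:main} meets the stronger requirement. Consider any algorithm, uniform or not, that meets the weaker one. Alice preprocesses $P\in\{0,1\}^m$ and sends the memory state to Bob. Bob feeds in $T\in\{0,1\}^m$ and outputs the last answer. This is a private-coin protocol for equality with error $\frac13$, and every such protocol needs $\Omega(\log m)$ bits~\cite[Chapter~3]{KN}.
\end{proof}

For error $n^{-c}$ and $n=m^{\Oh(1)}$, the complexity lies between $\Omega(\log n)$ and $\Oh(\log^2n/\log\log n)$ bits, and we do not determine it. We also leave open whether the table used in the next section can be avoided without increasing the space.

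\section{Construction of Synchronizing Hierarchies}\label{sec:build}

We prove Proposition~\ref{prop:hier} by building the levels from the bottom up. Suppose that the $j$-marks and $\ell_j$ are defined. If the text $P(\ell_j\dd m]$ does not have two different $j$-phrases, we put $r=j$. Otherwise, its $j$-phrases begin with $e_j\ge1$ copies of a string $u_j$ followed by a string $v_j\ne u_j$, and this defines $\ell_{j+1}$. It remains to choose labels that give $\alpha$ to $u_j$ and $\beta$ to $v_j$.

\subsection{Ticks and Addresses}

Counting symbols separately at every level would take $\Theta(\log^2m)$ bits. Instead, all levels share one mixed-radix counter, which is rounded up at each mark.

Every level has a set of \emph{ticks} that contains its marks. All positions are $0$-ticks. The \emph{weight} of a $j$-phrase $T(t\dd t']$ is the number of $j$-ticks in $(t\dd t']$. Let $B_j\ge e_j+1$ be the total weight of the phrases $u_j,\ldots,u_j,v_j$. The $(j+1)$-ticks are the $(j+1)$-marks together with every $j$-tick that is the $B_j$th since the previous $(j+1)$-tick. A $j$-mark is a tick at all levels up to $j$, so Fact~\ref{fct:cons} extends to ticks. In particular, the weight of a phrase depends only on the string. Our labels will satisfy the following rule: a phrase labeled $\alpha$ has the weight of $u_j$, and a phrase labeled $\beta$ has the weight of $v_j$.

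\begin{lemma}\label{lem:radix}
Whenever $B_j$ is defined, $B_0B_1\cdots B_j\le m^2$.
\end{lemma}
\begin{proof}
Let $C_i$ be the number of positive $i$-ticks of the text $P(\ell_i\dd m]$, so that $C_0=m$. For $i<j$, the text $P(\ell_{i+1}\dd m]$ starts at an $(i+1)$-mark of $P(\ell_i\dd m]$, so it has at most $C_i$ positive $i$-ticks. Split it into $(i+1)$-phrases and a tail, and write $B=B_i$.

By the rule above, a phrase contains $x\ge B$ $i$-ticks, and it receives $\lceil x/B\rceil$ $(i+1)$-ticks. We claim that $\lceil x/B\rceil\le2x/(B+1)$. This is clear if $B$ divides $x$. If $qB<x<(q+1)B$ with $q\ge1$, it follows from $(q+1)(B+1)\le2(qB+1)$, which is equivalent to $(q-1)(B-1)\ge0$. A tail with $x$ $i$-ticks receives $\lfloor x/B\rfloor\le2x/(B+1)$ $(i+1)$-ticks.

Hence $C_{i+1}\le2C_i/(B_i+1)\le C_i/\sqrt{B_i}$. Together with $\sqrt{B_j}\le B_j\le C_j$, this gives the claim.
\end{proof}

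This proves property~\ref{h:size}. In particular, there are at most $L=\lceil2\log m\rceil$ levels to label.

At the current position, let $d_i<B_i$ be the number of $i$-ticks since the last $(i+1)$-tick, and let $y_j$ be the number of $j$-ticks since the last $j$-mark. If $y_j\ge B_j$, the address of the $j$-tail is $\infty$. Otherwise, it is the number with digits $y_j,d_{j-1},\ldots,d_0$ in the radices $B_j,\ldots,B_0$, which is less than $m^2$ by Lemma~\ref{lem:radix}. All these digits are zero at a $j$-mark, so the address depends only on the tail.

Suppose that the next position is not a $j$-mark, and let $i\le j$ be the highest level at which it is a tick. Then the digit of level $i$ increases, and the more significant digits do not change. So the addresses increase strictly along any phrase of weight less than $B_j$. Labeled phrases have such weight, which proves property~\ref{h:addr}.

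\subsection{Labels}

The \emph{signature} of a $j$-phrase $Y$ of weight less than $B_j$ consists of its weight, the \emph{parity} $\bigoplus_{x\in\code_j(Y)}\chi_j(x)$, and a \emph{length record} specified in the next subsection. Here, $\chi_j:[0\dd\sigma m^2)\to\{0,1\}$ is a function that gives $u_j$ and $v_j$ different parities. A phrase is labeled $\alpha$ if it has the signature of $u_j$, and $\beta$ if it has the signature of $v_j$. All other strings are labeled $\bot$.

We take the functions $\chi_j$ from a fixed table, which consists of $\lceil m\log\sigma\rceil+1$ \emph{pages} with $2L$ functions each. Given a page, the construction goes through its functions in order. At each level, it tries unused functions until one separates $u_j$ from $v_j$. The page \emph{works} for $P$ if the construction ends before the page is exhausted.

\begin{lemma}\label{lem:table}
There is a table, depending only on $m$ and $\sigma$, in which every pattern has a page that works.
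\end{lemma}
\begin{proof}
Fill the table with independent random bits, and fix $P$ and a page. The sets $\code_j(u_j)$ and $\code_j(v_j)$ are different, and they depend only on functions tried at earlier levels. So each try succeeds with probability $\frac12$, conditioned on all previous ones. At most $L$ successes are needed, and $2L$ tries give that many with probability at least $\frac12$. Thus all pages fail for $P$ with probability less than $\sigma^{-m}$, and a union bound over the patterns completes the proof.
\end{proof}

The page number takes $\Oh(\log m)$ bits. A vector of $2L$ bits, indicating the successful tries, then identifies all functions $\chi_j$.

\subsection{Long Phrases}

Weights and parities do not control the actual length of a phrase, so we need the length records to obtain property~\ref{h:long}. Let $\pi_j=\ell_{j+1}-\ell_j$, which is known before the labels of level $j$ are chosen. Let $j^*$ be the first level with $\pi_j\ge m/(8L)$, if there is one.

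Below level $j^*$, and at all levels if $j^*$ does not exist, the length record is empty. At level $j^*$, it is the exact length, capped at $m+1$. By Fact~\ref{fct:cons}, every phrase above level $j^*$ then has length at least $\pi_{j^*}$. Hence, for $j>j^*$, the text $P(\ell_j\dd m]$ has at most $8L$ $j$-phrases. The nonzero differences of their lengths have $\Oh(\log^3m)$ prime factors in total, so some prime of size $\Oh(\log^4m)$ divides none of them. The length record at level $j$ is the length modulo this prime.

When the construction has ended, if $r-1>j^*$, we replace the record at level $r-1$ with the exact capped length. This does not change the label of any $(r-1)$-phrase of $P(\ell_{r-1}\dd m]$, so the hierarchy remains synchronizing for $P$.

\begin{lemma}\label{lem:double}
If $j^*\le j\le r-2$, then $\pi_{j+1}\ge2\pi_j$.
\end{lemma}
\begin{proof}
Among the $j$-phrases of $P(\ell_j\dd m]$, those labeled $\alpha$ have length $|u_j|$, and those labeled $\beta$ have length $|v_j|$. By Fact~\ref{fct:cons}, every $(j+1)$-phrase of $P(\ell_{j+1}\dd m]$ therefore has length at least $\pi_j$. The fragment $P(\ell_{j+1}\dd\ell_{j+2}]$ consists of at least two of them.
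\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:hier}]
Properties~\ref{h:size} and~\ref{h:addr} were shown above. For~\ref{h:long}, note that $m=\sum_{j<r}\pi_j+k|u|+|z|$, and that the levels with an empty record contribute at most $m/8$ to the sum. If $j^*$ does not exist, then $k|u|$ or $|z|$ exceeds $m/5$. Otherwise, Lemma~\ref{lem:double} gives $2\pi_{r-1}+k|u|+|z|\ge7m/8$, so one of $\pi_{r-1}$, $k|u|$, and $|z|$ exceeds $m/5$. Lengths are recorded exactly at level $r-1$, so every $r$-phrase of every text has length at least $\pi_{r-1}$.

For~\ref{h:track}, level $j$ stores $e_j$, $B_j$, and the signatures of $u_j$ and $v_j$. It maintains $d_j$, the counter $y_j$ capped at $B_j$, the parity and the length record of its tail, and the number of consecutive labels $\alpha$, capped at $e_j$. Apart from the length records, this takes $\Oh(\log B_j)$ bits in a self-delimiting encoding, which sums to $\Oh(\log m)$ by Lemma~\ref{lem:radix}. At most two levels have records of $\Oh(\log m)$ bits. By Lemma~\ref{lem:double}, at most $\log(8L)$ levels lie above $j^*$, so the other records and their primes take $\Oh((\log\log m)^2)$ bits in total.

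When a symbol arrives, we first update all parities, computing the addresses from the current digits one level at a time. We then update the length records, ticks, and marks from the bottom up. This needs $\Oh(\log m)$ bits of workspace and the table of Lemma~\ref{lem:table}, which depends only on $m$ and $\sigma$.
\end{proof}

\end{document}
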